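\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,enumitem}

\newcommand\RR{\mathbb{R}}
\newcommand\e{\varepsilon}
\newcommand\pa{\partial}
\newcommand\Y{\mathcal{Y}}
\newcommand\V{\mathcal{V}}
\newcommand\X{\mathcal{X}}
\newcommand\N{\mathcal{N}}
\newcommand\T{\mathcal{T}}
\newcommand\F{\mathcal{F}}
\newcommand\D{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\jp[1]{\langle #1\rangle}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Blow up for critical ZK in dimensions three and four]{Finite time blow up for the mass critical Zakharov--Kuznetsov equation in dimensions three and four}
\author{Claude}
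\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be the ground state of the mass critical Zakharov--Kuznetsov equation in dimension $d=3$ or $d=4$. Solutions in $H^1$ with mass less than $\|Q\|_{L^2}^2$ are global. We prove that, for every mass larger than $\|Q\|_{L^2}^2$, there are $H^1$ solutions which blow up in finite time. More precisely,\[
\|\nabla u(t)\|_{L^2}\sim C\,t^{-\nu}\quad\mbox{as } t\downarrow0,
\]
where any $\nu>1$ is allowed if $d=3$, and any $\nu>\frac32$ if $d=4$.

The rate is imposed by an explicit power-like tail. The proof uses no virial coercivity property and no numerical computation. They are replaced by time averaging along the linearized flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The mass critical (ZK) equation}

We study the equation
\begin{equation}\label{zk}
\mathrm{(ZK)}\qquad u_t+\pa_1\big(\Delta u+f(u)\big)=0,\qquad x=(x_1,x')\in\RR\times\RR^{d-1},
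\end{equation}
for real-valued $u$, in the two cases
\[
d=3,\quad f(u)=|u|^{4/3}u,\qquad\qquad d=4,\quad f(u)=u^2 .
\]
In both, $f$ is homogeneous of degree $p=1+\frac4d$. The quadratic equation was derived in \cite{ZK} for ion acoustic waves in a magnetized plasma. In dimension one, the power $p=1+\frac4d$ gives the critical generalized Korteweg--de Vries equation (gKdV).

The Cauchy problem can be solved locally in $H^1$, by Linares and Ramos \cite{LR} for $d=3$ and by Herr and Kinoshita \cite{HK} for $d=4$. Proposition~\ref{pr:cauchy} states the form that we use. With $F(u)=\int_0^uf$, the mass and the energy
\[
\int u^2,\qquad E(u)=\frac12\int|\nabla u|^2-\int F(u)
\]
are conserved. The scaling $u\mapsto\lambda^{d/2}u(\lambda^3t,\lambda x)$ preserves both the equation and the mass. The equation is also invariant under $(t,x_1)\mapsto(-t,-x_1)$, so it makes no difference whether blow up occurs forward or backward in time.

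Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. Then $E(Q)=0$, and $Q(x-te_1)$ solves \eqref{zk}. By the sharp Gagliardo--Nirenberg inequality \cite{W83}, an $H^1$ solution with $\|u\|_{L^2}<\|Q\|_{L^2}$ is global. Above this threshold, the formal analysis and the simulations of Klein, Roudenko and Stoilov \cite{KRS} indicate finite time blow up for $d=3$. To our knowledge, the existence of a blow up solution had not been proved in either dimension.

\subsection{Previous blow up results in dimensions one and two}

For (gKdV), blow up was proved by Merle \cite{Me01} and by Martel and Merle \cite{MM02}. Martel, Merle and Rapha\"el described the flow near the soliton \cite{MMR1}, constructed the minimal mass solution \cite{MMR2}, and showed that slowly decaying tails produce a continuum of blow up rates \cite{MMR3}. Further rates were obtained by Manatova \cite{Man} and by Martel and Pilod \cite{MP1,MP2}. Combet and Martel \cite{CM} found the sharp time and space asymptotics of the minimal mass solution. This theory rests on the coercivity of a virial quadratic form, which was proved in \cite{MM00} using the explicit formula for $Q$.

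For the cubic equation in dimension two, Farah, Holmer, Roudenko and Yang \cite{FHRY} proved blow up in finite or infinite time. Finite time blow up is due to Bozgan, Ghoul, Masmoudi and Yang \cite{BGMY} and to Chen, Lan and Yuan \cite{CLY}. These three works use a virial coercivity property which is checked numerically. Other blow up rates in dimension two are the subject of \cite{Inf}.

We know of no such coercivity property for \eqref{zk} with $d=3,4$. When $d=3$, there is the additional difficulty that $f$ is not of class $\mathcal C^3$.

\subsection{Main result}

Set $Q_{\lambda,\sigma}(x)=\lambda^{-d/2}Q\big((x-\sigma e_1)/\lambda\big)$.

\begin{theorem}[Finite time blow up]\label{th:main}
Let $d=3$ and $\nu>1$, or $d=4$ and $\nu>\frac32$. Let $M>\|Q\|_{L^2}^2$. There exist $t_0>0$, $\ell>0$, a positive function $V_0\in H^1(\RR^d)$, functions $\lambda(t)$ and $\sigma(t)$, and a solution $u\in\mathcal C((0,t_0],H^1)$ of \eqref{zk} with $\|u(t)\|_{L^2}^2=M$, such that, as $t\downarrow0$,
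\begin{gather}
\lambda(t)\sim\ell\,t^\nu,\qquad \sigma(t)\sim-\frac{t^{1-2\nu}}{(2\nu-1)\ell^2},\label{th1}\\
\big\|u(t)-Q_{\lambda(t),\sigma(t)}-V_0\big\|_{L^2}+\lambda(t)\big\|\nabla\big(u(t)-Q_{\lambda(t),\sigma(t)}\big)\big\|_{L^2}\to0 .\label{th2}
\end{gather}
In particular, $u$ blows up at $t=0$ and $\|\nabla u(t)\|_{L^2}\sim\ell^{-1}\|\nabla Q\|_{L^2}\,t^{-\nu}$.
\end{theorem}

\noindent\emph{Comments on the result.}

\smallskip
\emph{1.} The ground state mass is the sharp threshold for global existence in both dimensions. Moreover, take $M$ close to $\|Q\|_{L^2}^2$, and rescale and reflect $u(t)$ for small $t$. This gives initial data arbitrarily close to $Q$ in $H^1$ whose solutions blow up in finite positive time.

\smallskip
\emph{2.} The residue $V_0$ is explicit, see \eqref{V0}. On the negative $x_1$-axis, it behaves like a multiple of $|x_1|^{-\alpha}$, where
\[
\alpha=\frac{(3-\frac d2)\nu-1}{2\nu-1}.
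\]
The lower bounds on $\nu$ are exactly the conditions for this function $V_0$ to belong to $H^1$.

\smallskip
\emph{3.} We do not know whether the linearized flow has purely imaginary eigenvalues embedded in its continuous spectrum. We prove that there are at most finitely many, and that they do not affect the construction.

\smallskip
\emph{4.} The solutions of Theorem~\ref{th:main} are special. We make no claim about their stability, about the generic rate studied in \cite{KRS}, or about the case $M=\|Q\|_{L^2}^2$.

\subsection{Strategy and outline of the proof}

We use a backward construction, as in \cite{CM}. There, the blow up solution is a limit of solutions which start exactly on a refined profile, closer and closer to the singularity. The remainder is controlled by a linearized energy, divided by a power of the scale and weighted so as to forget what lies behind the soliton. An exchange of mass then ties the blow up rate to a power-like tail which does not move.

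Here, we prescribe the tail and let it select the rate. Driving blow up by a tail is an idea of \cite{MMR3}, and backward constructions with a prescribed residue appear in \cite{MP1,MP2}. The compactness method goes back to \cite{Me90,RS}. The profile is built in Section~\ref{s:profile}.

Two tools of \cite{CM} are missing here: the virial estimate and, for $d=3$, the expansion of the profile to any order. Both are replaced by averaging, which is the new ingredient. In the rescaled time $s$, the parameters vary at a slow rate $b$, and the dangerous terms in the energy estimate are $b$ times compact quadratic forms. The linearized flow is unitary on a suitable space. On its continuous subspace, compact forms have zero time average. On eigenfunctions, a dilation identity shows that the average has the right sign. The second order error of the profile also averages out, because $0$ is not an eigenvalue. The linear statements are proved in Section~\ref{s:linear}.

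In Section~\ref{s:uniform}, we transfer them to the nonlinear equation, obtain uniform estimates, and prove Theorem~\ref{th:main}. Appendix~\ref{s:cauchy} deals with the Cauchy problem.

\subsection{Notation}

Except in the appendix, all functions are radial in the transverse variable. We write $(\cdot,\cdot)$ for the $L^2$ scalar product, $\jp y=(1+|y|^2)^{1/2}$, and
\[
\Lambda g=\tfrac d2g+y\cdot\nabla g,\qquad Lg=-\Delta g+g-f'(Q)g,\qquad \N=\operatorname{span}\{\Lambda Q,\pa_1Q\}.
\]
The space $\Y$ consists of the smooth functions whose derivatives are all $O(e^{-c|y|})$, for some $c>0$. We write $g=O_\Omega(\delta)$ if
\[
|g|+|\nabla g|\lesssim\delta\,\Omega,\qquad \Omega(y)=\jp{y_1}^{C}e^{-c|y'|-c\max(y_1,0)},
\]
with constants $c,C>0$ depending only on $d$ and $\nu$. We write $g\approx\tilde g$ for $g\lesssim \tilde g\lesssim g$.

Let $\chi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $K\geq1$, the cut-off $\zeta_K(y)=\chi(-|y|/K)$ equals $1$ for $|y|\leq K$ and $0$ for $|y|\geq2K$. Finally, we set
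\[
\beta=3-\frac1\nu\in(2,3),\qquad \alpha=\frac{\beta-d/2}{\beta-1},\qquad \vartheta=\frac{3-\beta}{\beta-1}=\frac1{2\nu-1},\qquad\gamma=\frac{d-3}2 .
\]

\section{Nonlinear profile}\label{s:profile}

\subsection{The first order corrections}

The following facts are classical \cite{Kw,W85}. Recall also that $|\nabla^jQ|\lesssim Q\lesssim e^{-|y|}$.

\begin{lemma}[Properties of $L$]\label{le:L}
In our symmetry class, the following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\ker L=\RR\pa_1Q$, $L\Lambda Q=-2Q$ and $(Q,\Lambda Q)=0$.
\item If $g\in\Y$ and $(g,\pa_1Q)=0$, then $g\in L\Y$.
\item The form $(L\e,\e)$ is nonnegative on $H^1\cap Q^\perp$, with null space $\N$. On any closed complement of $\N$ in $H^1\cap Q^\perp$, it is equivalent to $\|\e\|_{H^1}^2$.
\end{enumerate}
\end{lemma}

Let $R\in\Y$ be the radial solution of $LR=f'(Q)$, so that $L(1+R)=1$. Set
\[
I=\int Q=\int Q^p,\qquad H(y')=\int_\RR\Lambda Q\,dy_1,\qquad W=-(1-\Delta_{y'})^{-1}H .
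\]
Note that $H\neq0$, since $\int H=-\frac d2I$. The profile $P$ and the constant $\theta$ below are the analogues of those in \cite{MMR1,CLY}. The function $1+R$ is used in \cite{MP1}.

\begin{lemma}[Properties of $P$]\label{le:P}
There exists $P$ such that $P-(1-\chi(y_1))W(y')\in\Y$ and $\pa_1LP=\Lambda Q$. It satisfies
\[
\kappa:=(P,Q)=\tfrac14\|H\|_{L^2}^2>0,\qquad \theta:=\frac{\|W\|_{H^1}^2}{2\kappa}\in(0,2],
\]
and
\begin{gather}
(P,\Lambda Q)+\frac12\int\pa_1\big(f'(Q)\big)P^2=-\theta\kappa,\label{id1}\\
\int\pa_1\big(f'(Q)\big)(1+R)P=-(R,\Lambda Q),\qquad (R,Q)=-\Big(1-\frac d4\Big)I.\label{id2}
\end{gather}
\end{lemma}

\begin{proof}
Let $g=-\int_{y_1}^\infty\Lambda Q$. The function $g-L((1-\chi)W)$ belongs to $\Y$. It is orthogonal to $\pa_1Q$, because $(g,\pa_1Q)=-(\Lambda Q,Q)=0$ and $L\pa_1Q=0$. Lemma~\ref{le:L} then gives $P$ with $LP=g$. Next,
\[
(P,Q)=-\tfrac12(LP,\Lambda Q)=-\tfrac12\int g\,\pa_1g=\tfrac14\|H\|_{L^2}^2,
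\]
and $\|W\|_{H^1}\leq\|H\|_{L^2}$ gives $\theta\leq2$.

Multiply $\pa_1LP=\Lambda Q$ by $P$ and integrate by parts. The boundary term at $y_1=-\infty$ is $-\frac12\|W\|_{H^1}^2$, and \eqref{id1} follows. Differentiating $L(1+R)=1$ gives $L\pa_1R=\pa_1(f'(Q))(1+R)$. Since $(\pa_1R,LP)=-(R,\Lambda Q)$, this proves the first identity in \eqref{id2}. Finally,
\[
(R,Q)=-\frac12\int f'(Q)\Lambda Q=-\frac12\Big(\frac{dp}2-d\Big)I=-\Big(1-\frac d4\Big)I.\qedhere
\]
\end{proof}

\subsection{The tail}

Let $\varrho(x_1)\geq1$ be smooth, with $\varrho=|x_1|$ for $x_1\leq-2$ and $\varrho=1$ for $x_1\geq0$. Let $\phi>0$ be smooth and radial on $\RR^{d-1}$, with $\phi(z)=1$ for $|z|\leq1$ and $\phi(z)=|z|^{-2}$ for $|z|\geq2$. Define
\begin{equation}\label{V0}
V_0(x)=\mu\,\varrho^{1-\alpha}\jp{x_1}^{-1}\phi(\varrho^\gamma x').
\end{equation}
The assumptions on $\nu$ say that $\alpha>\frac12$ if $d=3$ and $\alpha>\frac14$ if $d=4$. Equivalently, $2\alpha+(d-3)\gamma>1$, that is, $\varrho^\gamma V_0\in L^2$. We choose $\mu>0$ such that $\|V_0\|_{L^2}^2=M-\|Q\|_{L^2}^2$.

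Let $\Sigma$ be the algebra of smooth functions $g$ such that $|\pa_1^j\nabla_{x'}^kg|\lesssim\varrho^{\gamma k-j}$ for all $j,k\geq0$. Then $V_0\Sigma\subset H^1$. Fix an integer $J\geq6\beta/(3-\beta)$.

\begin{lemma}\label{le:V}
There exist $V_1,\dots,V_J\in V_0\Sigma$ such that $V(t)=\sum_{j=0}^Jt^jV_j$ satisfies, for small $t\geq0$,
\[
\cE:=V_t+\pa_1(\Delta V+f(V)),\qquad\|\cE(t)\|_{H^1}\lesssim t^J.
\]
In the region $\{x_1<-2,\ |x'|<|x_1|^{-\gamma}\}$, each $V_j$ depends only on $x_1$, and $|\pa_1^kV_j|\lesssim|x_1|^{-\alpha-j-k}$.
\end{lemma}

\begin{proof}
We have $\pa_1^j\nabla_{x'}^kV_0\in\varrho^{\gamma k-j}V_0\Sigma$ and $V_0^{p-1}\in\Sigma$. Since $2\gamma\leq1$, the operator $\pa_1\Delta$ preserves $V_0\Sigma$. If $V=V_0(1+tg(t))$, where $g$ is a polynomial in $t$ with coefficients in $\Sigma$, then $f(V)=V_0^p(1+tg)^p$ is a smooth function of small $t$ with values in $V_0\Sigma$. Its $j$-th Taylor coefficient $f_j$ involves only $V_0,\dots,V_j$. We define successively
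\[
(j+1)V_{j+1}=-\pa_1(\Delta V_j+f_j).
\]
Then $\cE=O(t^J)$ in $V_0\Sigma$. The last statement follows by induction from the same formula.
\end{proof}

\subsection{The formal blow up law}

For real numbers $b,v,q$, set $h_0=v(1+R)-bP$ and
\begin{equation}\label{Xistar}
\Xi_*=b\Lambda(vR-bP)-v\Big(\frac d2b+\alpha q\Big)R-\pa_1\Big(\alpha vq\,y_1f'(Q)+\frac12f''(Q)h_0^2\Big).
\end{equation}
This will be the second order error of the profile. We compute its scalar product with $Q$. Since $\int y_1f'(Q)\pa_1Q=-I$,
\[
-(\Xi_*,Q)=b(vR-bP,\Lambda Q)+v\Big(\frac d2b+\alpha q\Big)(R,Q)+\alpha Ivq-\frac12\int\pa_1\big(f'(Q)\big)h_0^2 .
\]
The term in $v^2$ vanishes by parity. From \eqref{id1} and \eqref{id2}, we obtain
\begin{equation}\label{law}
-\frac1\kappa(\Xi_*,Q)=\theta b^2+c_*v\Big(\alpha q-\Big(2-\frac d2\Big)b\Big),\qquad c_*=\frac{dI}{4\kappa}.
\end{equation}

Given $t\geq0$ and parameters $\lambda>0$, $\sigma<0$, $b\in\RR$, we define from now on
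\begin{equation}\label{param}
v=\lambda^{d/2}V(t,\sigma e_1),\qquad q=\frac\lambda{|\sigma|},\qquad X=\frac bq,\qquad Y=\frac{c_*v}q .
\end{equation}
We shall see that \eqref{law} leads to the planar vector field
\begin{equation}\label{field}
\mathbf f(X,Y)=\Big((\theta-1)X^2-X+Y\big(\alpha-(2-\tfrac d2)X\big),\ \ Y\big((\tfrac d2-1)X+\alpha-1\big)\Big).
\end{equation}
It vanishes at
\[
X_*=\frac1{\beta-1}>0,\qquad Y_*=\frac{\beta-\theta}{(\beta-1)(\beta-2)}>0 .
\]
Its Jacobian determinant there is $-(\beta-2)(\frac d2-1)X_*Y_*<0$, so the eigenvalues satisfy $\mu_-<0<\mu_+$. Let $\xi=(\xi_+,\xi_-)$ be the coordinates of $(X-X_*,Y-Y_*)$ in a basis of eigenvectors.

Let $r>0$ be small, and let $\sigma_0<0$ with $|\sigma_0|$ large. We call the parameters \emph{admissible} if
\begin{equation}\label{adm}
\sigma\leq\sigma_0,\qquad 0\leq t\leq|\sigma|^{-\vartheta/2},\qquad|\xi_\pm|\leq2r .
\end{equation}
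Then $X\approx Y\approx1$. Since $Y\approx\lambda^{d/2-1}|\sigma|^{1-\alpha}$, we find
\begin{equation}\label{sizes}
|\sigma|\approx\lambda^{1-\beta},\qquad b\approx v\approx q\approx\lambda^\beta,\qquad t^J\lesssim b^3 .
\end{equation}
The symbol $o(1)$ denotes a quantity which tends to $0$ as $\sigma\to-\infty$, uniformly over admissible parameters.

\subsection{Definition and estimates of the profile}

Let $\lambda,\sigma,b$ be $\mathcal C^1$ functions of time. We use the variables $y=(x-\sigma e_1)/\lambda$ and $s$, where $ds/dt=\lambda^{-3}$, and we set
\[
a=\frac{\lambda_s}\lambda,\qquad m_1=a-b,\qquad m_2=\frac{\sigma_s}\lambda-1,\qquad m=(m_1,m_2).
\]
With $\chi_\lambda(y)=\chi(\lambda y_1)$, the profile is
\[
U=Q+k+\V,\qquad k=vR-b\chi_\lambda P,\qquad\V(y)=\lambda^{d/2}V(t,\sigma e_1+\lambda y).
\]
Let $u$ be a solution of \eqref{zk}, and write
\begin{equation}\label{dec}
u(t,x)=\lambda^{-d/2}(U+\e)(s,y).
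\end{equation}
Then
\begin{equation}\label{eqe}
\e_s=\pa_1G+a\Lambda\e+m_2\pa_1\e+\Theta,\qquad G=-\Delta\e+\e-f(U+\e)+f(U),
\end{equation}
where
\begin{equation}\label{Theta}
\Theta=(a\Lambda+m_2\pa_1)(Q+k)-k_s-\pa_1\big(bL(\chi_\lambda P)+f'(Q)(\V-v)+B\big)-\tilde\cE .
\end{equation}
Here $\tilde\cE=\lambda^{3+d/2}\cE(t,\sigma e_1+\lambda y)$ and $B=f(U)-f(Q)-f(\V)-f'(Q)(U-Q)$.

\begin{lemma}[Error of the profile]\label{le:error}
For admissible parameters,
\begin{equation}\label{vs}
v_s=v\Big(\frac d2b+\alpha q\Big)+O(b|m|)+o(b^2)
\end{equation}
and
\begin{equation}\label{Thetadec}
\Theta=m_1\Lambda Q+m_2\pa_1Q+b_s\chi_\lambda P+\Xi+O_\Omega(b|m|)+O_{H^1}(b^3).
\end{equation}
The function $\Xi$ satisfies $\Xi=O_\Omega(b^2)$, and $\Xi=\Xi_*+o(b^2)$ in $\mathcal C^1$ on every compact set.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The tail.} For $x_1=\sigma+\lambda y_1$, we have $|\sigma|\jp y^{-1}\lesssim\varrho(x_1)\lesssim|\sigma|\jp y$. Also $\lambda|\sigma|^\gamma\lesssim\lambda^{(3-\beta)/2}$. Since $V\in V_0\Sigma$ and $V_0\lesssim\varrho^{-\alpha}$, we obtain, for $j\leq2$,
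\begin{equation}\label{Vbound}
|\nabla^j\V|+|\nabla^j(U-Q)|\lesssim b\jp y^C,\qquad \|U-Q\|_{L^\infty}\lesssim\lambda^{d/2}.
\end{equation}
For a small $c>0$, the ball $|y|\leq\lambda^{-c}$ corresponds to points of the region described in Lemma~\ref{le:V}. There, $V$ does not depend on $x'$, and
\[
V=\mu|\sigma|^{-\alpha}(1+o(1)),\qquad \frac{\pa_1V}V=\frac{\alpha+o(1)}{|\sigma|},\qquad \frac{|\pa_1^2V|}V\lesssim\frac1{\sigma^2},\qquad\frac{|V_t|}V\lesssim\frac1{|\sigma|}.
\]
This gives \eqref{vs}. It also gives $\V-v=\alpha vq\,y_1+o(b^2)$ in $\mathcal C^2$ on compact sets, and $|\nabla^j(\V-v)|\lesssim b^2\jp y$ for $|y|\leq\lambda^{-c}$ and $j\leq2$. Outside this ball, $b^{-1}$ is bounded by a power of $\jp y$. Hence \eqref{Vbound} yields $\pa_1(f'(Q)(\V-v))=O_\Omega(b^2)$.

\smallskip
\textbf{Step 2.} \emph{The nonlinear term.} We claim that $\pa_1B=O_\Omega(b^2)$. If $d=4$, this is clear from $B=k(2\V+k)$.

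Let $d=3$. We use the following consequence of the $\frac13$-H\"older continuity of $f''$. Suppose that, at some point, the derivatives of order at most $2$ of $g_1$ and $g_2$ are bounded by $K_1$ and $K_2$ respectively. Then those of $f(g_1+g_2)-f(g_2)$ are $O(K_1^{1/3}(K_1+K_2)^2)$ at this point.

Put $h=k+\V$, and let $\bar h=Cb\jp y^C$ be a bound for $h$ and its derivatives of order at most $2$. Write
\[
B=\big[f(Q+h)-f(h)-f(Q)-f'(Q)h\big]+\big[f(k+\V)-f(\V)\big].
\]
The derivatives of order at most $2$ of the second bracket are $O((b\Omega)^{1/3}\bar h^2)$. Those of the first bracket are $O(Q^{1/3}\bar h^2)$. Where $Q\leq2\bar h$, this follows from the remark above and a direct bound on $f(Q)+f'(Q)h$. Where $Q\geq2\bar h$, it follows from a direct bound on $f(h)$ and from
\[
f(Q+h)-f(Q)-f'(Q)h=h^2\int_0^1(1-\tau)f''(Q+\tau h)\,d\tau ,
\]
in which $f''$ is evaluated at points comparable to $Q$. The claim is proved.

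On a compact set, $Q$ is bounded below and $h=h_0+o(b)$ in $\mathcal C^2$. Therefore, in both dimensions, $\pa_1B=\frac12\pa_1(f''(Q)h_0^2)+o(b^2)$ in $\mathcal C^1$ on compact sets.

\smallskip
\textbf{Step 3.} \emph{Conclusion.} We have $k_s=v_sR-b_s\chi_\lambda P-ab(y_1\pa_1\chi_\lambda)P$ and $\|\tilde\cE\|_{H^1}\lesssim t^J\lesssim b^3$. The expression $\Theta+\tilde\cE$ is affine in $(m,b_s)$, and we define $\Xi$ as its value at $m=0$, $b_s=0$. This gives \eqref{Thetadec}.

The function $b(\Lambda Q-\pa_1L(\chi_\lambda P))$ is $O_\Omega(b)$ and is supported in $\{y_1\leq-1/\lambda\}$. There, $1\lesssim b\jp{y_1}^\beta$, so this function is $O_\Omega(b^2)$ after increasing the exponent in $\Omega$. The other terms of $\Xi$ are either explicit or treated in Steps 1 and 2.
\end{proof}

\section{Time averages for the linearized flow}\label{s:linear}

In this section, functions are complex-valued. By the usual energy estimates, $\pa_1L$ generates a strongly continuous group $e^{s\pa_1L}$ on each space $H^j$, $j\in\RR$. On $H^1$, this group preserves $(\e,Q)$ and $(L\e,\e)$. It leaves $\N$ invariant, and $\pa_1L$ is nilpotent on $\N$.

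\subsection{Embedded eigenvalues}

For real $\omega\neq0$, let
\[
E_\omega=\{\varphi\in H^1:\ \pa_1L\varphi=i\omega\varphi\},\qquad E=\bigoplus_{\omega\neq0}E_\omega .
\]
Set $\widetilde P=-\int_{y_1}^\infty P$.

\begin{lemma}\label{le:eigen}
The space $E$ has finite dimension, and $E\cap\N=\{0\}$. Every $\varphi\in E_\omega$ satisfies, with a constant independent of $\omega$,
\begin{gather}
\int\cosh(y_1/4)\big(|\nabla\varphi|^2+|\varphi|^2\big)\lesssim\int e^{-|y|/2}|\varphi|^2,\label{decay}\\
(\varphi,Q)=(\varphi,LP)=(\varphi,\widetilde P)=0,\label{orthphi}\\
\int\big(f''(Q)\Lambda Q-2\big)|\varphi|^2=-3(L\varphi,\varphi).\label{HF}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Decay.} Let $w(y_1)=(j^{-1}+e^{-y_1/4})^{-1}$, $j\geq1$. We multiply the equation by $w\bar\varphi$ and take the real part. After mollifying $\varphi$ and passing to the limit, we obtain Kato's identity \cite{Kato}:
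\[
\int w'\big(2|\pa_1\varphi|^2+|\nabla\varphi|^2+|\varphi|^2\big)-\int w'''|\varphi|^2=\int\big(w'f'(Q)-w\,\pa_1(f'(Q))\big)|\varphi|^2 .
\]
Here $|w'''|\leq w'/16$ and $0<w'\leq w\leq e^{y_1/4}$. Letting $j\to\infty$ gives \eqref{decay} with the weight $e^{y_1/4}$. The weight $e^{-y_1/4}$ is obtained in the same way, since $\varphi(-y_1,y')\in E_{-\omega}$.

\emph{Orthogonality.} By \eqref{decay}, we have $i\omega(\varphi,g)=-(\varphi,L\pa_1g)$ for $g=Q$, $LP$ and $\widetilde P$. Since
\[
L\pa_1Q=0,\qquad L\pa_1(LP)=-2Q,\qquad L\pa_1\widetilde P=LP,
\]
the three relations \eqref{orthphi} follow one after the other. On the other hand, $(\Lambda Q,LP)=-2\kappa$, $(\pa_1Q,LP)=0$ and $(\pa_1Q,\widetilde P)=-\kappa$. So no nonzero element of $\N$ satisfies \eqref{orthphi}. In particular, $E\cap\N=\{0\}$.

\emph{Finite dimension.} The form $(L\cdot,\cdot)$ is thus positive definite on $E$. It is preserved by the group, so the spaces $E_\omega$ are mutually orthogonal for it. If $\dim E=\infty$, there are eigenfunctions $\varphi_j$ such that $\|\varphi_j\|_{H^1}=1$ and $(L\varphi_j,\varphi_l)=0$ for $j\neq l$. Let $\varphi$ be a weak limit of a subsequence. By \eqref{decay} and local compactness, $\varphi$ is nonzero and satisfies \eqref{orthphi}. Letting $j\to\infty$ and then $l\to\infty$ gives $(L\varphi,\varphi)=0$. Hence $\varphi\in\N$, which is a contradiction.

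\emph{Proof of \eqref{HF}.} We use the dilation argument known from the quantum virial theorem \cite{We}. For $\tau>0$, set $\varphi_\tau(y)=\varphi(\tau y)$ and $L_\tau=-\Delta+\tau^2-\tau^2f'(Q(\tau y))$. Then $\pa_1L_\tau\varphi_\tau=i\omega\tau^3\varphi_\tau$. The identity
\[
(L_\tau\varphi_\tau,\pa_1L\varphi)=-(\pa_1L_\tau\varphi_\tau,L\varphi)
\]
holds by Plancherel's theorem, each side being a pairing between $H^{-1}$ and $H^1$. It gives $(L_\tau\varphi_\tau,\varphi)=\tau^3(L\varphi_\tau,\varphi)$, that is,
\[
\big((L_\tau-L)\varphi_\tau,\varphi\big)=(\tau^3-1)(L\varphi_\tau,\varphi).
\]
Divide by $\tau-1$ and let $\tau\to1$. Since $2f'(Q)+y\cdot\nabla(f'(Q))=f''(Q)\Lambda Q$, we obtain \eqref{HF}.
\end{proof}

\subsection{Choice of the orthogonality conditions}

The space $E$ is invariant under conjugation. By Lemma~\ref{le:eigen} and linear algebra, we can fix real functions $Z_1,Z_2\in\mathcal C_c^\infty$ which are \emph{orthogonal to $E$} and satisfy
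\[
(\Lambda Q,Z_1)=(\pa_1Q,Z_2)=1,\qquad(\Lambda Q,Z_2)=(\pa_1Q,Z_1)=0 .
\]
By Lemma~\ref{le:L},
\[
\X=\{\e\in H^1:\ (\e,Q)=(\e,Z_1)=(\e,Z_2)=0\}
\]
is a Hilbert space for $(L\cdot,\cdot)$, with norm equivalent to that of $H^1$. It contains $E$. Let $\Pi$ be the projection of $H^1\cap Q^\perp$ onto $\X$ along $\N$. Then $\T(s)=\Pi e^{s\pa_1L}$ is a strongly continuous unitary group on $\X$.

\begin{lemma}\label{le:point}
The eigenspaces of $\T$ are the nontrivial spaces $E_\omega$, $\omega\neq0$. In particular, $\T$ has no nonzero fixed vector.
\end{lemma}

\begin{proof}
If $\varphi\in\X$ and $\T(s)\varphi=e^{i\omega s}\varphi$, then $(\pa_1L-i\omega)\varphi\in\N$. If $\omega\neq0$, the operator $\pa_1L-i\omega$ is invertible on $\N$. So $\varphi+g\in E_\omega\subset\X$ for some $g\in\N$, and necessarily $g=0$.

If $\omega=0$, write $\pa_1L\varphi=c_1\Lambda Q+c_2\pa_1Q$. The distribution $L\varphi-c_1LP-c_2Q$ does not depend on $y_1$. Translating it in $y_1$ towards $+\infty$ shows that it is zero. Translating towards $-\infty$ then gives $c_1H=0$, so $c_1=0$. Thus $L\varphi=c_2Q$, and $\varphi\in\N\cap\X=\{0\}$.
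\end{proof}

\subsection{Averaged estimates}

Define
\[
l_j(\e)=-(\pa_1L\e,Z_j)\quad(j=1,2),\qquad\cQ_K(\e)=\int\big(f''(Q)\Lambda Q-2\zeta_K\big)|\e|^2 .
\]
For a continuous function $\Phi:\X\to\RR$, set
\[
\operatorname{Av}[\Phi]=\limsup_{T\to\infty}\ \sup_{\e\in\X,\ \|\e\|_{H^1}\leq1}\ \frac1T\int_0^T\Phi(\T(s)\e)\,ds .
\]

\begin{proposition}\label{pr:av}
The following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\operatorname{Av}[\cQ_K]\leq0$ for all large $K$.
\item $\operatorname{Av}[\,|l_1|\,]=\operatorname{Av}[\,|l_2|\,]=0$, and $\operatorname{Av}[\,|(\zeta_KP,L\cdot)|\,]\to0$ as $K\to\infty$.
\item $\operatorname{Av}[\operatorname{Re}(g,L\cdot)]=0$ for every $g\in H^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi_\omega$ be the orthogonal projection of $\X$ onto $E_\omega$. For a compact operator $S$ on $\X$,
\begin{equation}\label{rage}
\frac1T\int_0^T\T(-s)S\T(s)\,ds\longrightarrow\sum_\omega\Pi_\omega S\Pi_\omega\quad\mbox{in operator norm}.
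\end{equation}
This is a form of the RAGE theorem, see \cite{ReSi}. We recall the argument. By density, we may assume that $S$ is Hilbert--Schmidt. The mean ergodic theorem in the Hilbert--Schmidt class gives a limit $S_\infty$, which is compact and commutes with $\T$. Such an operator vanishes on the continuous subspace and preserves each $E_\omega$. Finally, $\Pi_\omega S_\infty\Pi_\omega=\Pi_\omega S\Pi_\omega$.

(i) The form $\cQ_K$ is compact on $\X$. For $\varphi\in E_\omega$, \eqref{HF} gives
\[
\cQ_K(\varphi)=-3(L\varphi,\varphi)+2\int(1-\zeta_K)|\varphi|^2.
\]
Since $\dim E<\infty$, this is nonpositive on every $E_\omega$ when $K$ is large. We conclude by \eqref{rage}.

(ii) On $E_\omega$, we have $l_j(\varphi)=-i\omega(\varphi,Z_j)=0$. Also, $(\zeta_KP,L\varphi)\to(LP,\varphi)=0$ as $K\to\infty$, by \eqref{decay} and \eqref{orthphi}. Apply \eqref{rage} to the squared moduli of these linear forms, and use the Cauchy--Schwarz inequality in $s$.

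(iii) There is $\tilde g\in\X$ such that $(g,L\e)=(\tilde g,L\e)$ on $\X$. By Lemma~\ref{le:point} and the mean ergodic theorem, $\frac1T\int_0^T\T(-s)\tilde g\,ds\to0$ in $\X$.
\end{proof}

\section{Uniform estimates}\label{s:uniform}

\subsection{The bootstrap setting}

Let $n>|\sigma_0|$ and $z\in[-2r,2r]$. At $t=0$, we take
\begin{equation}\label{init}
\sigma=-n,\qquad\xi_+=z,\qquad\xi_-=0,\qquad\e=0 .
\end{equation}
Since $d>2$, these conditions and \eqref{param} determine $\lambda$ and $b$. Then \eqref{dec} defines initial data in $H^1$. Let $u=u_{n,z}$ be the corresponding solution of \eqref{zk}.

For $t>0$, we determine $(\lambda,\sigma,b)$ by the condition $\e\in\X$. As long as the parameters are admissible and $\|\e\|_{H^1}$ is small, the Jacobian of this condition with respect to $(\log\lambda,\sigma/\lambda,b)$ is close to the matrix of scalar products of $(\Lambda Q,\pa_1Q,P)$ with $(Z_1,Z_2,Q)$. This matrix is triangular, with diagonal $(1,1,\kappa)$. By the implicit function theorem, the parameters can be continued as $\mathcal C^1$ functions of $t$, and they depend continuously on $u\in L^2$.

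Let $A>1$ be large and $\rho_0>0$ be small. We use the weight
\[
\psi=\frac1{1+\rho\,e^{-y_1/A}},\qquad\rho=\rho_0\lambda^\beta,\qquad\|\e\|_\psi^2=\int\psi\big(|\nabla\e|^2+\e^2\big).
\]
Thus the transition of $\psi$ takes place at a distance of order $|\log b|$ behind the soliton. With $\psi'=\pa_1\psi$, we have
\begin{equation}\label{psi}
\begin{gathered}
\psi'=\frac{\psi(1-\psi)}A=\frac\rho Ae^{-y_1/A}\psi^2,\qquad A|\psi''|+A^2|\psi'''|\leq2\psi',\\
\psi_s=-A\beta a\,\psi',\qquad\psi\gtrsim e^{-|y_1|/A}.
\end{gathered}
\end{equation}
For $w=\psi$ or $w=\psi'$, and $2\leq j\leq2p$, the H\"older and Sobolev inequalities give
\begin{equation}\label{sob}
\int w|\e|^j\leq\|\e\|_{L^j}^{j-2}\|w^{1/2}\e\|_{L^j}^2\lesssim\|\e\|_{H^1}^{j-2}\int w\big(|\nabla\e|^2+\e^2\big).
\end{equation}

Let $\eta>0$ be small. We denote by $[0,t^*]$ the largest interval on which the decomposition exists, \eqref{adm} holds, and
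\begin{equation}\label{BS}
\|\e\|_{H^1}\leq\eta,\qquad\|\e\|_\psi\leq\eta b .
\end{equation}
The constants are chosen in the order $r$, $A$, $\eta$, $\rho_0$, $\sigma_0$. All the estimates below hold on $[0,t^*]$, and they are uniform in $n$ and $z$. This applies in particular to the terms $o(1)$.

\begin{proposition}\label{pr:unif}
For every $n>|\sigma_0|$, there exists $z_n$ such that the solution $u_n=u_{n,z_n}$ satisfies $\sigma(t^*)=\sigma_0$. For these solutions, on $[0,t^*]$,
\[
\|\e\|_{H^1}=o(1),\qquad|m|=o(b),\qquad|\xi|=o(1).
\]
\end{proposition}

Sections~\ref{s:par} to~\ref{s:close} are devoted to the proof.

\subsection{Parameter estimates and conservation laws}\label{s:par}

\begin{lemma}[Modulation equations]\label{le:mod}
We have
\begin{equation}\label{mod}
m_j=l_j(\e)+O(b^2),\qquad b_s=-\frac1\kappa(\Xi_*,Q)+O\big(b\|\e\|_\psi\big)+o(b^2).
\end{equation}
In particular, $|m|\lesssim\eta b$, $|b_s|+|v_s|+|q_s|\lesssim b^2$ and $a\approx b$. The functions $\lambda$ and $\sigma$ are increasing, and $t\lesssim|\sigma|^{-\vartheta}$.
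\end{lemma}

\begin{proof}
By \eqref{Vbound},
\begin{equation}\label{GL}
|G-L\e|\lesssim b\jp y^C|\e|+\e^2+|\e|^p.
\end{equation}
Take the scalar product of \eqref{eqe} with $Z_1$, $Z_2$ and $Q$. We use \eqref{Thetadec}, \eqref{sob}, \eqref{BS} and $L\pa_1Q=0$. This gives
\begin{align*}
m_j&=l_j(\e)+O\big(b^2+b|m|+|b_s|\big),\\
(\chi_\lambda P,Q)\,b_s&=-(\Xi,Q)+O\big(b\|\e\|_\psi+b|m|+b^3\big).
\end{align*}
Moreover, $(\chi_\lambda P,Q)=\kappa+o(1)$, and $(\Xi,Q)=(\Xi_*,Q)+o(b^2)$ by Lemma~\ref{le:error} and dominated convergence. We deduce \eqref{mod} and the bounds on the derivatives.

Finally, $dt=\lambda^2(1+m_2)^{-1}d\sigma$ and $\lambda^2\approx|\sigma|^{-1-\vartheta}$, which gives the bound on $t$.
\end{proof}

\begin{lemma}[Global bound]\label{le:global}
We have $\|\e\|_{H^1}=o(1)$.
\end{lemma}

\begin{proof}
Note that $\|k\|_{H^1}^2\lesssim b^2/\lambda$, $(Q,\V)=O(b)$ and $\|\V\|_{L^2}=\|V_0\|_{L^2}+o(1)$. Splitting the integral at $y_1=0$, we also have
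\[
|(\V,\e)|\lesssim\|V_0\|_{L^2(x_1<\sigma)}\|\e\|_{L^2}+\|\e\|_\psi=o(1).
\]
Hence
\begin{equation}\label{mass}
\|u\|_{L^2}^2=M+\|\e\|_{L^2}^2+o(1).
\end{equation}
Since $\e(0)=0$ and $\sigma$ is increasing, the conservation of mass gives $\|\e\|_{L^2}=o(1)$.

Next, $\|\nabla\V\|_{L^2}^2+\|\V\|_{L^{p+1}}^{p+1}\lesssim\lambda^2$. At $t=0$, we expand the energy at $Q$, using $E(Q)=0$ and $E'(Q)=-Q$:
\[
\lambda^2|E(u)|=|E(U)|\lesssim b+\frac{b^2}\lambda+\lambda^2\lesssim\lambda^2 .
\]
The last inequality holds because $\beta>2$. So $E(u)$ is bounded uniformly in $n$ and $z$.

At any time, $\|\e\|_{L^{p+1}}=o(1)$ by interpolation, and $(\nabla Q,\nabla\e)=o(1)$. Therefore
\[
o(1)=\lambda^2E(u)=E(U+\e)=\tfrac12\|\nabla\e\|_{L^2}^2+o(1).\qedhere
\]
\end{proof}

\subsection{Weighted energy estimate}

Set
\[
\F=\int\psi\,\mathfrak e,\qquad\mathfrak e=|\nabla\e|^2+\e^2-2\big(F(U+\e)-F(U)-f(U)\e\big).
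\]

\begin{lemma}[Local energy]\label{le:energy}
The following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Coercivity:} $\F\approx\|\e\|_\psi^2$.
\item \emph{Time variation:} there exist a constant $C_1$ and numbers $\delta_K$, tending to $0$ as $K\to\infty$, such that for each $K\geq1$,
\begin{equation}\label{dF}
\F_s\leq3a\F+\cR_K+\big(\delta_K+o_K(1)\big)b^3,
\end{equation}
where
\[
\cR_K=b\,\cQ_K(\e)+2(\zeta_K\Xi_*,L\e)+C_1b^2\big(|m_1|+|m_2|+|(\zeta_KP,L\e)|\big).
\]
\end{enumerate}
Here $o_K(1)$ tends to $0$ as $\sigma\to-\infty$, for fixed $K$.
\end{lemma}

\begin{proof}
(i) Let $\tilde\e=\psi^{1/2}\e$. By \eqref{Vbound}, \eqref{psi}, \eqref{sob} and Lemma~\ref{le:global},
\[
\F=(L\tilde\e,\tilde\e)+\big(O(A^{-1})+o(1)\big)\|\e\|_\psi^2 .
\]
The scalar products of $\tilde\e$ with $Q$, $Z_1$ and $Z_2$ are $O(\rho\|\e\|_\psi)$. For $A$ large, the claim follows from Lemma~\ref{le:L}.

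\smallskip
(ii) Let $g=f(U+\e)-f(U)$ and $N=g-f'(U)\e$. Set
\[
\cL(\Phi)=2\int\psi\big(\nabla\Phi\cdot\nabla\e+\Phi\e-\Phi g\big),\qquad\Gamma=U_s-a\Lambda U-m_2\pa_1U,\qquad\D=\int\psi'\big(|\nabla\e|^2+\e^2\big).
\]
Under the joint variation $(\Lambda\e,\Lambda U)$ of $(\e,U)$, the variation of $\F$ is $2\F-2\int\psi\e^2-\int y_1\psi'\mathfrak e$, because $\frac d2(p+1)=d+2$. Under $(\pa_1\e,\pa_1U)$, it is $-\int\psi'\mathfrak e$. Hence \eqref{eqe} gives
\[
\F_s=2a\F+f_1+f_2+f_3+f_4,
\]
where
\begin{align*}
f_1&=\cL(\pa_1G),&f_2&=\int\big(\psi_s-(ay_1+m_2)\psi'\big)\mathfrak e,\\
f_3&=-2\int\psi\,\Gamma N-2a\int\psi\e^2,&f_4&=\cL(\Theta).
\end{align*}
This identity is understood after integration in time, see Proposition~\ref{pr:cauchy}.

\medskip
\textbf{Control of $f_1$.} Integrating by parts,
\[
f_1=-\int\psi'G^2-2\int\psi'\big(|\nabla\pa_1\e|^2+(\pa_1\e)^2\big)+\int\psi'''(\pa_1\e)^2-2\int\pa_1(\psi'\pa_1\e)\,g .
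\]
We have $G^2\geq\frac12(\e-\Delta\e)^2-g^2$ and
\[
\int\psi'(\e-\Delta\e)^2=\int\psi'\big(\e^2+2|\nabla\e|^2+(\Delta\e)^2\big)-\int\psi'''\e^2 .
\]
Therefore $f_1\leq-\frac14\D+C\int\psi'g^2$. Now $g^2\lesssim(Q^2+o(1))\e^2+|\e|^{2p}$. By \eqref{psi}, \eqref{sob} and Lemma~\ref{le:global},
\[
\int\psi'g^2\lesssim\rho\|\e\|_\psi^2+o(1)\D ,
\]
with a constant independent of $\rho_0$. Since $\rho\approx\rho_0a$, we can fix $\rho_0$ so small that
\[
f_1\leq-\tfrac15\D+a\F .
\]
From now on, constants may depend on $\rho_0$.

\medskip
\textbf{Control of $f_2$.} The coefficient of $\mathfrak e$ is $O(b\jp{y_1}\psi')$, and $|\mathfrak e|\lesssim|\nabla\e|^2+\e^2+|\e|^{p+1}$. The region $|y_1|\leq b^{-1/2}$ contributes $o(1)\D$. Outside this region, $\jp{y_1}\psi'\lesssim b^4$, and we use $\|\e\|_{H^1}\leq1$. Thus
\[
|f_2|\leq o(1)\D+o(b^3).
\]

\textbf{Control of $f_3$.} By Lemma~\ref{le:mod},
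\[
\Gamma=-a\Lambda Q-m_2\pa_1Q+\V^\sharp+O_{L^\infty}(b^2),\qquad\V^\sharp=\big(\lambda^{1+d/2}\pa_1V+\lambda^{3+d/2}V_t\big)(t,\sigma e_1+\lambda y).
\]
Since $|\pa_1V|+|V_t|\lesssim V_0$, we have $|\V^\sharp|\lesssim\min(\lambda^{1+d/2},\lambda b\jp y^C)$ everywhere, and $|\V^\sharp|\lesssim\lambda b$ for $y_1\leq0$. We claim that
\[
\int\psi|\V^\sharp N|=o(b^3).
\]
If $d=4$, then $N=\e^2$ and $\lambda^3=o(b)$, which proves the claim. If $d=3$, then $|N|\lesssim(Q^{1/3}+\lambda^{1/2})\e^2+|\e|^{7/3}$, and
\[
|\V^\sharp|(Q^{1/3}+\lambda^{1/2})\lesssim\lambda b+\lambda^3=o(b).
\]
For the last term, we use \eqref{sob} on $\{y_1\leq0\}$, and $\|\e\|_{H^1(y_1>0)}\lesssim b$ on $\{y_1>0\}$:
\[
\int\psi|\V^\sharp||\e|^{7/3}\lesssim\lambda b^3+\lambda^{5/2}b^{7/3}=o(b^3).
\]
This proves the claim.

Next, $N=\frac12f''(Q)\e^2$ if $d=4$, while $|N-\frac12f''(Q)\e^2|\lesssim(\lambda^{1/2}+|\e|^{1/3})\e^2$ if $d=3$. Using \eqref{sob}, Lemma~\ref{le:global}, $1-\psi\leq\rho e^{-y_1/A}$ and $\psi\geq\psi\zeta_K$, we obtain
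\[
f_3\leq b\,\cQ_K(\e)+Cb^2|m|+o_K(1)b^3 .
\]

\textbf{Control of $f_4$.} We treat each term of \eqref{Thetadec}. First, $(\Lambda Q,L\e)=(\pa_1Q,L\e)=0$. By \eqref{GL} and $1-\psi\leq\rho e^{-y_1/A}$, it follows that
\[
|\cL(m_1\Lambda Q+m_2\pa_1Q)|\lesssim b^2|m| .
\]
The term $O_{H^1}(b^3)$ contributes $O(b^4)$.

The remaining terms do not decay as $y_1\to-\infty$, and we control them with $\D$. By \eqref{psi}, $\psi^2/\psi'=A\rho^{-1}e^{y_1/A}$. The Cauchy--Schwarz inequality and \eqref{sob} give
\begin{equation}\label{plateau}
|\cL(\Phi)|\leq\frac1{20}\D+\frac Cb\int\big(\Phi^2+|\nabla\Phi|^2\big)e^{y_1/A}.
\end{equation}
For $A$ large, $\Omega^2e^{y_1/A}$ is integrable. So the term $O_\Omega(b|m|)$ contributes at most $\frac1{20}\D+Cb^2|m|$.

Let $\Phi=b_s\chi_\lambda P+\Xi$, which is $O_\Omega(b^2)$. By \eqref{plateau},
\[
|\cL((1-\zeta_K)\Phi)|\leq\frac1{20}\D+\delta_Kb^3,\qquad\delta_K=C\int_{|y|\geq K}\Omega^2e^{y_1/A}.
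\]
On the support of $\zeta_K$, we have $\psi=1+o_K(1)$ and $\chi_\lambda=1$ for small $\lambda$. By \eqref{GL} and Lemma~\ref{le:error},
\[
\cL(\zeta_K\Phi)=2b_s(\zeta_KP,L\e)+2(\zeta_K\Xi_*,L\e)+o_K(1)b^3 .
\]

\textbf{Conclusion.} We add these estimates and use $|b_s|\lesssim b^2$. The multiples of $\D$ are absorbed by the term $-\frac15\D$ from $f_1$, and \eqref{dF} follows.
\end{proof}

\subsection{Averaging}

A direct estimate only gives $|\cR_K|\leq C_Kb^3$, which does not improve \eqref{BS}. The time average of $\cR_K$ satisfies a better upper bound.

\begin{lemma}\label{le:block}
Let $\delta>0$. For every sufficiently large $K$, there exist $T>0$ and $\sigma_1<0$ with the following property. If the interval of rescaled times $[s_1,s_1+T]$ is contained in the bootstrap interval and $\sigma(s_1)\leq\sigma_1$, then
\[
\int_{s_1}^{s_1+T}\cR_K\,ds\leq\delta\,T\,b(s_1)^3 .
\]
\end{lemma}

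\begin{proof}
For admissible parameters, $b^{-2}\Xi_*$ is a linear combination, with bounded coefficients, of finitely many fixed functions. Let $\mathcal S$ be the closure of the set of these functions $b^{-2}\Xi_*$. By Proposition~\ref{pr:av}, for every large $K$ there exists $T$ such that
\begin{equation}\label{linav}
\frac1T\int_0^T\Big[\cQ_K(\hat\e)+2(\zeta_K\hat\Xi,L\hat\e)+C_1\big(|l_1(\hat\e)|+|l_2(\hat\e)|+|(\zeta_KP,L\hat\e)|\big)\Big]ds\leq\frac\delta2
\end{equation}
whenever $\hat\Xi\in\mathcal S$ and $\hat\e(s)=\T(s)\hat\e_0$, with $\hat\e_0\in\X$ real and $\|\hat\e_0\|_{H^1}\leq1$.

Suppose that the conclusion fails for these $K$ and $T$ along a sequence of solutions and intervals $[s_j,s_j+T]$, with $\sigma(s_j)\to-\infty$. Let $b_j=b(s_j)$ and $\e_j(s)=b_j^{-1}\e(s_j+s)$ for $s\in[0,T]$. By Lemma~\ref{le:mod}, along a subsequence, $b/b_j\to1$ and the ratios $v/b_j$ and $q/b_j$ converge to constants, uniformly on $[0,T]$. So $b_j^{-2}\Xi_*$ converges to some $\hat\Xi\in\mathcal S$ which does not depend on $s$.

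The weights $\psi$ tend to $1$ locally uniformly. By \eqref{BS}, the sequence $\e_j$ is bounded in $L^\infty([0,T],H^1_{\rm loc})$. By \eqref{eqe}, \eqref{Thetadec}, \eqref{GL} and \eqref{mod},
\[
\pa_s\e_j=\pa_1L\e_j+l_1(\e_j)\Lambda Q+l_2(\e_j)\pa_1Q+O(b_j)\quad\mbox{in }L^\infty([0,T],H^{-2}_{\rm loc}).
\]
By Ascoli's theorem, a subsequence converges in $\mathcal C([0,T],L^2_{\rm loc})$ to a function $\hat\e$. It satisfies $\hat\e(s)\in\X$ and $\|\hat\e(s)\|_{H^1}\leq\eta\leq1$, and it solves the limiting linear equation. By Duhamel's formula, $\hat\e(s)-e^{s\pa_1L}\hat\e(0)\in\N$. Hence $\hat\e(s)=\T(s)\hat\e(0)$.

Each term of $b_j^{-3}\cR_K$ converges, uniformly on $[0,T]$, to the corresponding term in the bracket of \eqref{linav}. For $m_1$ and $m_2$, this follows from \eqref{mod}. For $\cQ_K$, we also use the decay of $f''(Q)\Lambda Q$ and the bound $\psi\gtrsim e^{-|y_1|/A}$. We reach a contradiction with \eqref{linav}.
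\end{proof}

\begin{lemma}\label{le:small}
We have $\|\e\|_\psi=o(b)$ and $|m|=o(b)$.
\end{lemma}

\begin{proof}
Let $\delta>0$. Take $K$ large, with $\delta_K\leq\delta$, and let $T$ be given by Lemma~\ref{le:block}. Consider a time $s$ at which $|\sigma|$ is large. Since $\sigma$ is increasing, $|\sigma|$ is also large at all earlier times. By \eqref{dF},
\[
\big(\lambda^{-3}\F\big)_s\leq\lambda^{-3}\big(\cR_K+2\delta b^3\big),
\]
and $\F$ vanishes initially.

Divide the interval between the initial time and $s$ into blocks of length $T$ and a last, shorter block. On each block, $\lambda$ and $b$ vary by a factor $1+O(bT)$, and $|\cR_K|\leq C_Kb^3$. We apply Lemma~\ref{le:block} on the complete blocks and the direct bound on the last one:
\[
\lambda^{-3}\F(s)\leq4\delta\int^s\lambda^{-3}b^3\,ds'+2C_KT\lambda^{-3}b^3(s).
\]
Now $\lambda^{-3}b^3\approx\lambda^{2\beta-3}\lambda_s/\lambda$ and $2\beta>3$. Therefore $\F\leq(C\delta+2C_KTb)b^2$, with $C$ independent of $\delta$. This proves $\F=o(b^2)$. We conclude by Lemma~\ref{le:energy}~(i) and \eqref{mod}.
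\end{proof}

\subsection{Closing the bootstrap}\label{s:close}

For $|\sigma_0|$ large, Lemmas~\ref{le:mod}, \ref{le:global} and~\ref{le:small} strictly improve \eqref{BS} and the bound on $t$ in \eqref{adm}. It remains to control $\xi$.

Let $\tau=-\log|\sigma|$, so that $\tau_s=q(1+m_2)$. By \eqref{law}, \eqref{vs}, \eqref{mod} and Lemma~\ref{le:small}, up to errors $o(b^2)$,
\[
b_s=\theta b^2+c_*v\Big(\alpha q-\Big(2-\frac d2\Big)b\Big),\qquad v_s=v\Big(\frac d2b+\alpha q\Big),\qquad q_s=q(b+q).
\]
Thus $\frac d{d\tau}(X,Y)=\mathbf f(X,Y)+o(1)$, with $\mathbf f$ given by \eqref{field}. In other words,
\begin{equation}\label{xi}
\frac{d\xi_\pm}{d\tau}=\mu_\pm\xi_\pm+O(|\xi|^2)+o(1).
\end{equation}
For $r$ small and $|\sigma_0|$ large, \eqref{xi} shows that $|\xi_-|<r$ on $[0,t^*]$. It also shows that $|\xi_+|$ is increasing whenever $|\xi_+|\geq r$. For fixed $n$, the solution is bounded in $H^1$ on the bootstrap interval. So it exists beyond $t^*$, and at $t^*$ either $\sigma=\sigma_0$ or $|\xi_+|=2r$.

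We select $z$ by a connectedness argument, as in \cite{CMM,MMR3}. Let $I_\pm$ be the set of $z\in[-2r,2r]$ such that $\pm\xi_+>r$ at some time in $[0,t^*]$ at which $\sigma<\sigma_0$. These two sets are disjoint, and $\pm2r\in I_\pm$.

They are also relatively open. Indeed, let $z\in I_+$, and assume $z\leq r$, the other case being clear. There is a time $t_1$ such that $\xi_+(t_1)>r$, while $|\xi_+|<2r$ and $\sigma<\sigma_0$ on $[0,t_1]$. For $z'$ close to $z$, Proposition~\ref{pr:cauchy}~(ii) shows that the two sets of parameters stay close as long as both bootstraps hold. So the bootstrap for $z'$ cannot end before $t_1$, and $z'\in I_+$. The same proof applies to $I_-$.

Hence there exists $z_n\notin I_+\cup I_-$. For this value, $|\xi_+|\leq r$ on $[0,t^*]$, and so $\sigma(t^*)=\sigma_0$.

Finally, let $\xi^n$ denote the function $\xi$ for this solution, and put $\tau_0=-\log|\sigma_0|$. We integrate \eqref{xi} forward for $\xi_-$ and backward for $\xi_+$:
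\begin{align*}
|\xi^n_-(\tau)|&\leq\int_{-\log n}^\tau e^{\mu_-(\tau-\tau')}\big(Cr|\xi^n|+o(1)\big)\,d\tau',\\
|\xi^n_+(\tau)|&\leq re^{-\mu_+(\tau_0-\tau)}+\int_\tau^{\tau_0}e^{-\mu_+(\tau'-\tau)}\big(Cr|\xi^n|+o(1)\big)\,d\tau'.
\end{align*}
The number $\bar\xi=\limsup_{\tau\to-\infty}\sup_{n\geq e^{-\tau}}|\xi^n(\tau)|$ therefore satisfies $\bar\xi\leq C'r\bar\xi$. For $r$ small, $\bar\xi=0$. Proposition~\ref{pr:unif} is proved.

\subsection{Proof of Theorem~\ref{th:main}}

Let $(\lambda_n,\sigma_n,b_n,\e_n)$ be the decomposition of $u_n$. Since $Y=Y_*+o(1)$,
\begin{equation}\label{lam}
\lambda_n=c_1|\sigma_n|^{-\frac1{\beta-1}}(1+o(1)),\qquad c_1=\Big(\frac{Y_*}{c_*\mu}\Big)^{\frac2{d-2}}.
\end{equation}
Integrating $dt=\lambda_n^2(1+m_2)^{-1}d\sigma_n$ from $t=0$, we find
\begin{equation}\label{time}
t\approx|\sigma_n(t)|^{-\vartheta}-n^{-\vartheta},\qquad t=\frac{c_1^2}\vartheta\Big(|\sigma_n(t)|^{-\vartheta}(1+o(1))-n^{-\vartheta}\Big).
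\end{equation}
In particular, there exists $t_0>0$ such that $t^*\geq t_0$ for all large $n$. On any interval $[t_1,t_0]$ with $t_1>0$, the solutions $u_n$ are bounded in $H^1$. On such an interval, $\lambda_n^{\pm1}$, $\sigma_n$, $b_n$ and their derivatives are bounded too.

We claim that $(u_n(t_0))$ is precompact in $L^2$. Let $\delta>0$. By \eqref{dec} and Proposition~\ref{pr:unif}, we can choose $t_1>0$ small and then $K_1$ large such that $\int_{|x|>K_1}u_n^2(t_1)\leq\delta$ for all large $n$. The local mass identity and the $H^1$ bound give, on $[t_1,t_0]$,
\[
\Big|\frac d{dt}\int(1-\zeta_K)u_n^2\Big|\leq\frac{C(t_1)}K .
\]
So $\int_{|x|>2K}u_n^2(t_0)\leq2\delta$ for $K$ large. Together with the $H^1$ bound, this proves the claim.

After extracting a subsequence, $u_n(t_0)$ converges in $L^2$ to some $u_0\in H^1$, and the parameters converge locally uniformly on $(0,t_0]$. Let $u$ be the solution of \eqref{zk} with $u(t_0)=u_0$. By Proposition~\ref{pr:cauchy}~(ii), as long as $u$ exists, $u_n(t)\to u(t)$ in $L^2$, and hence weakly in $H^1$. The uniform $H^1$ bounds pass to the limit, so $u$ exists on $(0,t_0]$. By \eqref{mass} at $t=0$, its mass is $M$.

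Passing to the limit in \eqref{lam} and \eqref{time}, we obtain $t\sim\vartheta^{-1}c_1^2|\sigma|^{-\vartheta}\sim(2\nu-1)\lambda^2|\sigma|$. This gives \eqref{th1} for some $\ell>0$. By weak lower semicontinuity, the remainder $\e(t)$ of $u$ tends to $0$ in $H^1$ as $t\downarrow0$. Since $\|k\|_{H^1}\to0$ and $V(t)\to V_0$ in $H^1$, \eqref{th2} follows from \eqref{dec}.\qed

\appendix
\section{The Cauchy problem}\label{s:cauchy}

For $d=3$, the local theory is due to Linares and Ramos \cite{LR}. Since $f$ is not smooth and we need weighted energy identities, we give a short proof in a class suited to them.

\begin{proposition}\label{pr:cauchy}
The following holds for \eqref{zk}.
\begin{enumerate}[label=\emph{(\roman*)}]
\item For $u_0\in H^1$, there is a solution $u\in\mathcal C([-T,T],H^1)$, where $T>0$ depends only on $\|u_0\|_{H^1}$. It is unique in the class described in the proof.
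\item Let $u$ and $\tilde u$ be two solutions bounded in $H^1$ by $M_0$ on an interval of length at most $1$. Then, for all $t,t'$ in this interval,
\[
\|u(t)-\tilde u(t)\|_{L^2}\leq C(M_0)\|u(t')-\tilde u(t')\|_{L^2}^{1/2}.
\]
\item Mass and energy are conserved. The weighted mass and energy identities used in Section~\ref{s:uniform} hold after integration in time.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S(t)=e^{-t\pa_1\Delta}$. In any dimension, Plancherel's theorem in $(t,x')$ gives the smoothing estimate
\begin{equation}\label{kato}
\|\nabla S(t)\varphi\|_{L^\infty_{x_1}L^2_{x',t}}\lesssim\|\varphi\|_{L^2}.
\end{equation}

\emph{Case $d=4$.} Herr and Kinoshita \cite{HK} prove local well-posedness in $H^j(\RR^4)$ for every real $j>0$, by contraction in a Bourgain space $X^{j,\frac12+}$. This gives (i). It also gives (ii), by taking $j=\frac12$ and interpolating. As usual, the bilinear estimate propagates higher regularity, so $u$ is a limit of smooth solutions in $X^{1,\frac12+}$. By \eqref{kato}, this space controls $\|\nabla^2u\|_{L^\infty_{x_1}L^2_{x',t}}$, and (iii) follows by approximation. Note that the profile $U$ is smooth, and that its derivatives are square integrable against $\psi$.

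\emph{Case $d=3$.} We work on a time interval of length $T<1$. We have
\[
\|S(t)\varphi\|_{L^4_{t,x}}\lesssim\|\varphi\|_{L^2},\qquad\|S(t)\varphi\|_{L^2_{x_1}L^8_{x',t}}\lesssim\|\varphi\|_{H^1}.
\]
For the first bound, fix the frequency $\xi_1$ dual to $x_1$. The flow is then a Schr\"odinger flow in $x'\in\RR^2$ with time $\xi_1t$, and its $L^4_{t,x'}$ Strichartz constant is $C|\xi_1|^{-1/4}$. We conclude by the embedding $\dot H^{1/4}(\RR)\subset L^4(\RR)$ and Minkowski's inequality. The second bound follows by interpolation between the trivial $L^2_{t,x}$ estimate and the maximal function estimate of Ribaud and Vento \cite{RV}:
\[
\|S(t)\varphi\|_{L^2_{x_1}L^\infty_{x',t}}\lesssim\|\varphi\|_{H^j}\quad\mbox{for every } j>1 .
\]
Define
\begin{align*}
\|u\|_{Y^0}&=\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^4_{t,x}}+\|\nabla u\|_{L^\infty_{x_1}L^2_{x',t}},\\
\|u\|_{Y^1}&=\|u\|_{Y^0}+\|\nabla u\|_{Y^0}+\|u\|_{L^2_{x_1}L^8_{x',t}}.
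\end{align*}
By interpolation, $\|S(t)\varphi\|_{L^3_{t,x}}\lesssim T^{1/6}\|\varphi\|_{L^2}$. Each norm entering $Y^0$ or $Y^1$ satisfies $\|u\|^2\leq\sum_i\|\mathbf 1_{I_i}(t)u\|^2$ for every partition of the time interval. Since $\frac32<2$, duality and the Christ--Kiselev argument \cite{CK} give
\[
\Big\|\int_0^tS(t-t')g(t')\,dt'\Big\|_{Y^j}\lesssim T^{1/6}\|g\|_{L^{3/2}_tW^{j,3/2}_x},\qquad j=0,1.
\]
H\"older's inequality yields
\[
\big\||u|^{4/3}g\big\|_{L^{3/2}_{t,x}}\leq\|u\|_{L^2_{x_1}L^8_{x',t}}^{4/3}\|g\|_{L^\infty_{x_1}L^2_{x',t}},\qquad
\big\||u|^{1/3}g\tilde g\big\|_{L^{3/2}_{t,x}}\leq\|u\|_{L^2_{t,x}}^{1/3}\|g\|_{L^4_{t,x}}\|\tilde g\|_{L^4_{t,x}}.
\]
Consequently,
\begin{align*}
\|\pa_1f(u)\|_{L^{3/2}_tW^{1,3/2}_x}&\lesssim\|u\|_{Y^1}^{7/3},\\
\|\pa_1(f(u)-f(\tilde u))\|_{L^{3/2}_{t,x}}&\lesssim\big(\|u\|_{Y^1}+\|\tilde u\|_{Y^1}\big)^{4/3}\|u-\tilde u\|_{Y^0}.
\end{align*}
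For $T$ small, the Duhamel map is therefore a contraction on a ball of $Y^1$ endowed with the distance of $Y^0$. This gives (i), with uniqueness in $Y^1$. It also gives a Lipschitz estimate in $L^2$, which implies (ii).

For (iii), let $u_\delta$ be a mollification of $u$ in $x$. It solves \eqref{zk} up to the error $\pa_1\big(f(u_\delta)-(f(u))_\delta\big)$. By the two H\"older inequalities above and the continuity of $f'$ and $f''$, this error tends to $0$ in $L^{3/2}_tW^{1,3/2}_x$. In the mass and energy identities, it is tested against functions which are bounded in the dual norm. Indeed, $u\in L^3_tW^{1,3}_x$, and $f(u)\in L^3_{t,x}$ because $u\in L^4_tL^\infty_x\cap L^\infty_tL^6_x$. Second derivatives of $u$ appear only in the flux terms, with the exponentially decaying weight $\psi'$. These terms converge since $\nabla^2u\in L^\infty_{x_1}L^2_{x',t}$. Letting $\delta\to0$ proves (iii).
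\end{proof}

\end{document}
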